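\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Interior curvature estimates]
{Interior curvature estimates for concave Weingarten equations
on Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a purely interior curvature estimate for graphs satisfying
$f(\kappa)=\psi$ in an arbitrary Riemannian manifold. Here $f$ is any
elliptic, concave and homogeneous curvature function whose level set
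approaches its asymptotes at a nonintegrable rate. The condition holds
whenever $f$ is H\"older continuous with exponent greater than $1/2$ up to
the boundary of its cone, and it also covers the borderline cases of scalar
curvature and of the quotients $\sigma_k/\sigma_{k-2}$. Counterexamples show
that it is necessary as well as sufficient for all curvature functions of
surfaces, for all curvature functions on the positive cone, on $\Gamma_2$ or
on the $m$-convex cones, and for all weighted geometric means of consecutive
quotients. The proof uses no algebraic property of $f$. It rests on a bounded
function, built from the hypersurface itself, on which the linearized operator
is arbitrarily large wherever it degenerates.
\end{abstract}

\maketitle

\section{Introduction}

A basic question about a fully nonlinear elliptic equation is whether the
second derivatives of a solution can be bounded without any information at the
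boundary. We study this question for the Weingarten equation
\begin{equation}\label{eq}
f(\kappa)=\psi(X,\nu),
\end{equation}
where $\kappa=(\kappa_1,\dots,\kappa_n)$ are the principal curvatures and $\nu$
is the unit normal at the point $X$ of a hypersurface $M$ in a Riemannian
manifold of dimension $n+1\ge3$.

As in the work of Caffarelli, Nirenberg and Spruck \cite{CNS3,CNS5}, let
$\Gamma\neq\R^n$ be an open convex symmetric cone containing the positive
cone $\Gamma_n$. By a \emph{curvature function} we mean a symmetric function
$f\in C^\infty(\Gamma)\cap C(\overline\Gamma)$ such that
\begin{gather}
f_i:=\partial f/\partial\kappa_i>0\ \text{ in }\Gamma,\label{f1}\\
f\text{ is concave and homogeneous of degree one},\label{f2}\\
f>0\ \text{ in }\Gamma,\qquad f=0\ \text{ on }\partial\Gamma.\label{f3}
\end{gather}
We set $f=0$ outside $\Gamma$. Then $f$ is continuous and nondecreasing in
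each variable on $\R^n$, and the statement $f(\kappa)>0$ includes the
admissibility condition $\kappa\in\Gamma$. The standard examples are built
from the elementary symmetric functions $\sigma_k$ on the cones
$\Gamma_k=\{\sigma_1,\dots,\sigma_k>0\}$.

When boundary data or a subsolution are available, second order estimates are
known for very general $f$. Guan and Jiao \cite{GJ} proved them for Hessian
type equations on Riemannian manifolds, and Sheng, Urbas and Wang \cite{SUW}
proved Pogorelov type bounds for \eqref{eq} with affine boundary values.
Purely interior estimates are a different matter. The one in \cite{GJ} comes
from a strict Ma--Trudinger--Wang condition on the lower order terms. Without
such help the answer depends on $f$: Heinz \cite{Heinz} proved the estimate for
Monge--Amp\`ere equations in two variables, while the examples of Pogorelov
\cite{Pog} and Urbas \cite{Urbas} show that it fails for $\sigma_k$ when
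$k\ge3$.

The positive results for \eqref{eq} have mostly been found one operator at a
time. The quotient $\sigma_k/\sigma_{k-1}$ is treated in \cite{SUW}. For
$\sigma_2$, Guan and Qiu \cite{GQ} obtained the estimate under a convexity
assumption, Qiu \cite{Qiu} in dimension three, and Qiu and Yan \cite{QY} in
all dimensions. For $\sigma_k/\sigma_{k-2}$ it is due to Liu \cite{Liu} when
$k=n$, to Wang \cite{Wang} for convex solutions, and to Han and Ma \cite{HM}
for admissible ones. The theorems of \cite{QY,HM} concern constant $\psi$ in
Euclidean space. They build on the solution by Li and Wu \cite{LW} of the
corresponding problem for $\sigma_2(D^2u)=1$, previously known in dimensions
three \cite{WY} and four \cite{SY}. For further results on Hessian equations
in $\R^n$ see \cite{QY2,LW2,HLT}; a class of general Hessian operators is
considered in \cite{LW2}.

Our aim is to identify the property of $f$ that decides the question. Let
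\[
\Gamma_\infty=\{\mu\in\R^{n-1}:(\mu,t)\in\Gamma\text{ for some }t\},
\]
and write $\one$, or $\one_m$, for the vector $(1,\dots,1)\in\R^m$. For
$A\ge1$ and $0<s\le1$ define, with $\inf\emptyset=\infty$,
\begin{equation}\label{tau}
\begin{aligned}
\tau_A(s)=\inf\big\{t\ge0:\ & f(\mu,t)\ge1\text{ for some }
\mu\in[-A,A/s]^{n-1}\\
&\text{with }\mu-s\one\notin\Gamma_\infty\big\}.
\end{aligned}
\end{equation}
Thus $\tau_A(s)$ measures how large one curvature must be when the others are
within $s$ of $\partial\Gamma_\infty$. Our condition is
\begin{equation}\label{O}
\int_0^\delta\tau_A(s)\,ds=\infty\qquad
\text{for all }A\ge1\text{ and }0<\delta\le1 .
\end{equation}

The problem is local, so we work in a coordinate cylinder. Let $\Lambda\ge1$
and let $g$ be a smooth Riemannian metric on
$Z=\overline B_2\times[-\Lambda,\Lambda]\subset\R^{n+1}$. Let $\psi$ be a
smooth positive function on the unit tangent bundle of $(Z,g)$. We consider
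graphs
\begin{equation}\label{graph}
M=\{(x,u(x)):x\in B_2\},\qquad u\in C^\infty(B_2),\quad
|u|<\Lambda,\quad |Du|\le\Lambda .
\end{equation}
The normal $\nu$ points downward, and the sign of $\kappa$ is such that convex
graphs in Euclidean space have $\kappa_i\ge0$. We denote by $\nabla^2_\nu\psi$
the Hessian of $\psi(X,\cdot)$ on the unit sphere.

\begin{theorem}\label{main}
Let $f$ be a curvature function satisfying \eqref{O}. Suppose that
$\psi=\psi(X)$ or, more generally, that for some $\theta>0$
\begin{equation}\label{psi}
\psi+\nabla_\nu^2\psi(\xi,\xi)\ge\theta\qquad
\text{for all unit vectors }\xi\perp\nu .
\end{equation}
Then every graph \eqref{graph} which solves \eqref{eq} satisfies
\begin{equation}\label{est}
\sup_{B_1}|\kappa|\le C,
\end{equation}
where $C$ depends only on $f$, $\Lambda$, $\theta$, $\inf\psi$,
$|\psi|_{C^2}$, $|g|_{C^3}$ and $|g^{-1}|_{C^0}$. Condition \eqref{psi} may
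be omitted if $f\sum f_i\ge c|\kappa|$ in $\Gamma$ for some $c>0$, as is the
case for $f=\sigma_2^{1/2}$.
\end{theorem}

There is no convexity assumption on $M$ and no restriction on the curvature of
$g$. By \eqref{f3} and \eqref{est} the equation is uniformly elliptic over
$B_1$, so the Evans--Krylov and Schauder theories bound all higher
derivatives. Some condition on the dependence of $\psi$ on $\nu$ is needed in
general, by the examples of Guan, Ren and Wang \cite{GRW}.

Let us say that $f$ \emph{has interior estimates} if, for every $\Lambda$,
every $g$ and every positive $\psi=\psi(X)$, a bound \eqref{est} holds for all
solutions \eqref{graph} of \eqref{eq}. To state a converse, for $1\le m<n$ and
$\mu\in\R^m$ put
\begin{equation}\label{taumu}
\tau_{A,\mu}(s)=\inf\Big\{t\ge0:
f\Big(\mu+s\one_m,\ \frac As\one_{n-m-1},\ t\Big)\ge1\Big\}.
\end{equation}

\begin{theorem}\label{converse}
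Let $f$ be a curvature function. Suppose that $(\mu,t\one_{n-m})\notin\Gamma$
for all $t$, and that $\tau_{A,\mu}$ is integrable near $0$ for some $A\ge1$.
Then $f$ does not have interior estimates. In fact, for one fixed real
analytic metric there are solutions \eqref{graph} of $f(\kappa)=1$, with
$\Lambda$ fixed, whose curvature at the origin is arbitrarily large.
\end{theorem}

Together the two theorems settle the question for large classes of equations.
Let $\cP_m$ be the cone of vectors for which the sum of any $m$ components is
positive.

\begin{theorem}\label{class}
Let $f$ be a curvature function.

{\rm (i)} $f$ has interior estimates if $\Gamma_\infty=\R^{n-1}$, or if
\[
f(\kappa)\le C|\kappa|^{1-\gamma}\dist(\kappa,\partial\Gamma)^\gamma
\quad\text{in $\Gamma$, for some }\gamma\in(\tfrac12,1].
\]

{\rm (ii)} Suppose $\Gamma_\infty=\cP_m$ for some $1\le m<n$. This holds for
$\Gamma=\Gamma_n$ with $m=1$, for $\Gamma=\Gamma_2$ with $m=n-1$, and for
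$\Gamma=\cP_m$. Then $f$ has interior estimates if and only if \eqref{O}
holds. When $m=n-1$ the condition reads
\begin{equation}\label{simple}
\int_0^1\frac{d\epsilon}{f(1,\epsilon,\dots,\epsilon)^2}=\infty .
\end{equation}

{\rm (iii)} Let $2\le k\le n$ and
\[
f=\prod_{j=1}^k\Big(\frac{\sigma_j}{\sigma_{j-1}}\Big)^{\alpha_j}
\ \text{ on }\Gamma_k,\qquad
\alpha_j\ge0,\quad\alpha_k>0,\quad\sum\alpha_j=1 .
\]
Then $f$ has interior estimates if and only if \eqref{O} holds, and this
happens exactly when $\alpha_k>\frac12$, or $\alpha_k=\frac12$ and
$\alpha_{k-1}>0$.
\end{theorem}

When $n=2$ the cone $\Gamma_\infty$ is $\R$ or $\cP_1$, so (i) and (ii)
classify all curvature functions of surfaces. By (iii),
$(\sigma_k/\sigma_l)^{1/(k-l)}$ has interior estimates in every Riemannian
manifold exactly when $k-l\le2$. The exponent $\frac12$ in (i) cannot be
included: for $k\ge3$ both $(\sigma_k/\sigma_{k-2})^{1/2}$ and
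$(\sigma_1\sigma_k/\sigma_{k-1})^{1/2}$ satisfy the bound with
$\gamma=\frac12$, but only the first has interior estimates.

\begin{remark}
Condition \eqref{O} is uniform along $\partial\Gamma_\infty$, whereas
Theorem~\ref{converse} tests one $\mu$ at a time. We do not prove that
\eqref{O} is necessary for every $f$ on every cone. Also, our counterexamples
use a curved metric, and in Euclidean space a weaker condition may suffice.
\end{remark}

The estimates in \cite{GJ} are driven by the inequality
$\cL(\underline u-u)\ge\theta(1+\sum f_i)$, where $\cL$ is the linearized
operator and $\underline u$ is a subsolution. Our main new tool is a
replacement for $\underline u-u$ which is made from $M$ alone. Let $M'$ be the
part of $M$ over $B_{7/4}$. A smooth function $\tilde\Phi$ \emph{supports}
$\Phi$ at $X$ if $\tilde\Phi\le\Phi$ near $X$ with equality at $X$.

\begin{theorem}\label{barrier}
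Let $f$ be a curvature function satisfying \eqref{O}, and let $M$ be a graph
\eqref{graph} with $f(\kappa)\ge1$. For every $K>0$ there is a continuous
function $\Phi:M'\to[0,1]$ which is supported at each $X\in M'$ by a function
$\tilde\Phi$ satisfying, in a principal frame at $X$,
\begin{equation}\label{key}
|\nabla\tilde\Phi|\le C_K,\qquad
\sum f_i\nabla_{ii}\tilde\Phi\ge K\sum f_i-C_K\big(f(\kappa)+\min_if_i\big).
\end{equation}
Here $C_K$ depends only on $K$, $f$, $\Lambda$, $|g|_{C^2}$ and
$|g^{-1}|_{C^0}$.
\end{theorem}

The point is that $K$ is arbitrary while the oscillation of $\Phi$ is fixed.
This resembles Catlin's property (P) in complex analysis \cite{Catlin}. Each
building block of $\Phi$ is a sup-convolution of $u$, and we differentiate it
by pairing the tangent spaces at two points isometrically. That device is
familiar from \cite{IL,ALM}, and it is used for interior estimates in
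\cite{QY,HM}; a three-point maximum principle is used in \cite{HLT}. The new
step is to maximize over the scale of the convolution as well. The gradient
bound and \eqref{O} allow us to penalize the scale so weakly that, at the
maximum, one second derivative of $u$ is smaller than $\tau_A$. The equation
then forces the remaining curvatures away from $\partial\Gamma_\infty$, and
this produces the large term in \eqref{key}. No auxiliary Dirichlet problem,
Jacobi inequality or integration by parts is needed.

Section~\ref{prelim} collects formulas and two elementary lemmas.
Theorem~\ref{barrier} is proved in Section~\ref{sbarrier} and
Theorem~\ref{main} in Section~\ref{sest}. The counterexamples are constructed
in Section~\ref{sfail}, and Theorem~\ref{class} is deduced in
Section~\ref{sclass}.

\section{Preliminaries}\label{prelim}

For a symmetric matrix $S$ with eigenvalues $\lambda(S)$ let
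$F(S)=f(\lambda(S))$, and call $S$ admissible if $\lambda(S)\in\Gamma$. We use
the following standard facts; see \cite{CNS3}. The admissible matrices form a
convex cone on which $F$ is concave. They have positive trace, so
$\lambda_{\min}\ge-(n-1)\lambda_{\max}$. If $\kappa_1\ge\dots\ge\kappa_n$ then
$f_1\le\dots\le f_n$. By \eqref{f2}, for $\kappa\in\Gamma$ and every
admissible $S$,
\begin{equation}\label{euler}
\sum f_i\kappa_i=f(\kappa),\qquad \sum f_iS_{ii}\ge F(S),\qquad
\cF:=\sum f_i\ge f(\one).
\end{equation}
Let $\cA$ be the compact set of matrices $a\ge0$ with $\tr a=1$ and
$\tr(aS)\ge0$ for all admissible $S$. It is invariant under orthogonal
conjugation, and by \eqref{euler} it contains
$\cF^{-1}\operatorname{diag}(f_1,\dots,f_n)$. We also need the inequality of
Andrews \cite{Andrews} and Gerhardt \cite{Gerhardt}: at
$\operatorname{diag}(\kappa)$, for every symmetric $B$,
\begin{equation}\label{AG}
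-F^{ij,kl}B_{ij}B_{kl}\ge
2\sum_{i:\,\kappa_i<\kappa_1}\frac{f_i-f_1}{\kappa_1-\kappa_i}B_{1i}^2 .
\end{equation}

We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the metric $g$,
$\bar\nabla$ for its connection, and $\nabla$ for the connection of $M$.
Tangent vectors are also regarded as vectors of $\R^{n+1}$, where $\|\cdot\|$
is comparable to the Euclidean norm $|\cdot|$. Let $\pi:\R^{n+1}\to\R^n$ be
the projection, and let $\cC_X(\xi,\xi)\in\R^{n+1}$ be the quadratic map given
by the Christoffel symbols of $g$ at $X$. With $w=u(x)-x_{n+1}$ we have
$\nu=\bar\nabla w/W$, where $W=\|\bar\nabla w\|$ lies between two positive
constants. The second fundamental form
$h(\xi,\xi)=\langle\bar\nabla_\xi\nu,\xi\rangle$ is given by
\begin{equation}\label{h}
W\,h(\xi,\xi)=D^2u(\pi\xi,\pi\xi)-dw\big(\cC(\xi,\xi)\big),
\end{equation}
and a geodesic $X(t)$ of $M$ satisfies, in coordinates,
\begin{equation}\label{geod}
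\ddot X=-\cC_X(\dot X,\dot X)-h(\dot X,\dot X)\,\nu .
\end{equation}
Write $h_{ijk}=\nabla_kh_{ij}$ and $h_{ijkl}=\nabla_l\nabla_kh_{ij}$. In an
orthonormal principal frame the Gauss and Codazzi equations give
\begin{equation}\label{simons}
\begin{aligned}
h_{ijk}&=h_{ikj}+O(1),\\
h_{11ii}&=h_{ii11}+\kappa_1^2\kappa_i-\kappa_1\kappa_i^2+O(1+|\kappa|),
\end{aligned}
\end{equation}
where the errors are controlled by the curvature of $g$ and its first
derivative.

The conditions in \eqref{tau} and \eqref{taumu} are closed, and for $s$ away
from $0$ the vector $\mu$ in \eqref{tau} is bounded. Hence $\tau_A$ and
$\tau_{A,\mu}$ are lower semicontinuous. The first lemma puts \eqref{tau} in
matrix form.

\begin{lemma}\label{alg}
Let $A\ge3n$ and $0<s_0\le1$. There is $\delta>0$ with the following property.
Suppose that $a\in\cA$, $s_0\le s\le1$, and $S$ is a symmetric matrix with
\[
F(S)\ge1,\qquad S\le\frac As I,\qquad \tr(aS)\le\frac s2,\qquad
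\tr(aS^2)\le\Big(\frac A{3n}\Big)^2 .
\]
Then $\langle S\omega,\omega\rangle\ge\tau_A(s)-A$ for every unit vector
$\omega$ with $\langle a\omega,\omega\rangle\le\delta$.
\end{lemma}

\begin{proof}
We first show $S\ge-AI$. Put $N=A/(3n)\ge1$ and take a basis in which
$S=\operatorname{diag}(\lambda)$, with $\lambda_n$ smallest. Choose $k$ with
$a_{kk}\ge1/n$; then $|\lambda_k|\le\sqrt n\,N$. If
$\lambda_n\ge-\sqrt{2n}\,N$ we are done. Otherwise $a_{nn}<1/(2n)$.
Interchanging $\lambda_k$ and $\lambda_n$ gives another admissible matrix, so
\[
0\le\tr(aS)+(a_{kk}-a_{nn})(\lambda_n-\lambda_k)
\le1+\frac{\lambda_n-\lambda_k}{2n}.
\]
Hence $\lambda_n\ge-\sqrt n\,N-2n\ge-A$.

Let $\mu\in[-A,A/s]^{n-1}$ be the eigenvalues of the quadratic form $S$
restricted to $\omega^\perp$. We claim that $\mu-s\one\notin\Gamma_\infty$ if
$\delta$ is small. If not, compactness gives limiting data $a,s,S,\omega$ with
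$a\omega=0$, $\tr(aS)\le s/2$ and $\mu-s\one\in\overline{\Gamma_\infty}$.
Then $\mu-\frac34s\one\in\Gamma_\infty$, so the block matrix
$S'=\operatorname{diag}(S|_{\omega^\perp}-\frac34sI,\,t')$ is admissible for
some $t'$. But $\tr(aS')=\tr(aS)-\frac34s<0$, contrary to $a\in\cA$.

Finally let $t=\langle S\omega,\omega\rangle$ and let $R$ be the reflection
across $\omega^\perp$. The matrix $\frac12(S+RSR)$ has eigenvalues $(\mu,t)$,
so $f(\mu,t)\ge1$ by concavity. Thus $\max(t,0)\ge\tau_A(s)$. Since $t\ge-A$,
the lemma follows.
\end{proof}

The second lemma is the only place where nonintegrability is used.

\begin{lemma}\label{profile}
Let $\vartheta:(0,\rho]\to[0,\infty]$ be lower semicontinuous with
$\int_0^{\rho/2}\vartheta=\infty$, and let $N,D_0>0$. Then there are
$\rho'\in(0,\rho)$ and $b\in C^2[\rho',\rho]$ such that
\[
\min b=0,\qquad b(\rho'),\,b(\rho)\ge D_0,\qquad
(r\,b(r))''\le\vartheta(r)-N .
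\]
\end{lemma}

\begin{proof}
Choose a continuous function $k$, supported in some interval $[r_*,\rho/2]$
with $r_*>0$, such that $0\le k\le\vartheta$ and $\int k\ge2D_0+2+N\rho$. Put
\[
b_0(r)=\frac1r\int_0^r(r-t)k(t)\,dt+\frac{r_*}r-\frac N2r .
\]
Then $(rb_0)''=k-N$, $b_0(r_*)\le1$ and $b_0(\rho)\ge D_0+1$. Since
$b_0\to\infty$ as $r\to0$, there is $\rho'<r_*$ with $b_0(\rho')\ge D_0+1$.
Take $b=b_0-\min_{[\rho',\rho]}b_0$.
\end{proof}

\section{Proof of Theorem \ref{barrier}}\label{sbarrier}

In this section $c,C,c_1,C_0,C_1$ denote positive constants which depend only
on $n$, $\Lambda$, $|g|_{C^2}$ and $|g^{-1}|_{C^0}$. Put
\[
L=2\sqrt n\,\Lambda,\qquad D_0=2\Lambda(L+\Lambda)+1,\qquad
\rho_0=\frac1{4(L+2\Lambda)} .
\]
By a \emph{profile} we mean a function $b\in C^2[\rho',\rho]$, where
$0<\rho'<\rho\le\rho_0$, with $\min b=0$ and $b\ge D_0$ at both endpoints.
Let $\mathbf e_1,\dots,\mathbf e_n$ be the standard basis of $\R^n$. Given a
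profile $b$ and an index $i$, define for $X=(x,u(x))\in M'$
\begin{equation}\label{phi}
\phi(X)=\max_{\substack{\rho'\le r\le\rho\\ |v-L\mathbf e_i|\le2\Lambda}}
\Big\{\frac{u(x+rv)-u(x)}r-\frac12|v-L\mathbf e_i|^2-b(r)\Big\}.
\end{equation}
This function is continuous and
\begin{equation}\label{phibound}
-\Lambda L\le\phi\le\Lambda(L+2\Lambda).
\end{equation}
It is important that neither \eqref{phibound} nor the constants below depend
on the profile.

\begin{lemma}\label{twopoint}
For each $X\in M'$ there exist a number $r\in(\rho',\rho)$, a self-adjoint
map $S$ of $T_XM$, a vector $\xi_0\in T_XM$, a linear map
$\Pi:T_XM\to\R^n$, and a function $\tilde\phi$ supporting $\phi$ at $X$ with
gradient $p=\nabla\tilde\phi(X)$, such that the following hold for some
numbers $c\le W\le C$, $|\gamma|\le C$ and all $\xi\in T_XM$:
\begin{gather}
F(S)\ge1,\qquad \|S\|\le C_0/r,\qquad \|p\|\le C/r,\label{a}\\
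\begin{aligned}
\nabla^2\tilde\phi(\xi,\xi)\ge{}&\frac Wr\langle S\xi,\xi\rangle
+c\|S\xi\|^2-C\langle p,\xi\rangle^2\\
&-C\|\xi\|^2-\frac\gamma r\,h(\xi,\xi),
\end{aligned}\label{b}\\
\|\xi_0\|\le C,\qquad (rb)''(r)\ge W\langle S\xi_0,\xi_0\rangle-C,\label{c}\\
|\Pi\xi_0-L\mathbf e_i|\le\Lambda,\qquad
|\Pi\xi-\pi\xi|\le Cr\big(\|\xi\|+|\langle p,\xi\rangle|\big).\label{d}
\end{gather}
\end{lemma}

\begin{proof}
Let $(r,v)$ attain the maximum in \eqref{phi}, and put $y=x+rv$ and
$Y=(y,u(y))$. Then $|Y-X|\le Cr$. By \eqref{phibound} and the choice of $D_0$,
$r$ is not an endpoint. The gradient in $v$ of the expression in \eqref{phi}
is $Du(y)-(v-L\mathbf e_i)$, which points inward on the sphere
$|v-L\mathbf e_i|=2\Lambda$. So $v$ is interior too, and
\begin{equation}\label{v}
v-L\mathbf e_i=Du(y).
\end{equation}
Subscripts $X$ and $Y$ will indicate where a quantity is evaluated. We take
$W=W_Y$ and $\gamma=dw_Y(\nu_X)$.

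\emph{Second variation.} For $\zeta\in\R^{n+1}$ let
\[
\Psi(\zeta)=\frac{\zeta_{n+1}}r
-\frac12\Big|\frac{\pi\zeta}r-L\mathbf e_i\Big|^2-b(r).
\]
Then $\Psi(Y'-X')\le\phi(X')$ for $(X',Y')\in M\times M$ near $(X,Y)$, with
equality at $(X,Y)$. By \eqref{v}, $d\Psi=-dw_Y/r$ at $Y-X$. Let $X(t)$ and
$Y(t)$ be geodesics of $M$ through $X$ and $Y$ with initial velocities $\xi$
and $\eta$. Since $dw_Y(\eta)=0$, at $t=0$ we have
\begin{equation}\label{first}
\frac d{dt}\Psi(Y-X)=\frac{dw_Y(\xi)}r=:\langle p,\xi\rangle ,
\end{equation}
and $\|p\|\le C/r$. By \eqref{geod},
\[
\begin{aligned}
\frac{d^2}{dt^2}\Psi(Y-X)={}&\frac Wrh_Y(\eta,\eta)-\frac\gamma rh_X(\xi,\xi)
-\frac{|\pi(\eta-\xi)|^2}{r^2}\\
&+\frac1rdw_Y\big(\cC_Y(\eta,\eta)-\cC_X(\xi,\xi)\big).
\end{aligned}
\]
The difference of the Christoffel terms is at most
$C(r|\xi|^2+|\xi||\eta-\xi|+|\eta-\xi|^2)$. Hence
\begin{equation}\label{second}
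\frac{d^2}{dt^2}\Psi(Y-X)\ge\frac Wrh_Y(\eta,\eta)-\frac\gamma rh_X(\xi,\xi)
-C|\xi|^2-C\frac{|\eta-\xi|^2}{r^2}.
\end{equation}
For $\xi=0$ the left side is nonpositive, so the principal curvatures at $Y$
are at most $C/r$. By admissibility, $\|h_Y\|\le C_0/r$.

\emph{Pairing the tangent spaces.} The matrix $J=g_Y^{-1/2}g_X^{1/2}$ is an
isometry from $g_X$ to $g_Y$ with $|J-I|\le Cr$. Let $\nu'=\pm J\nu_X$, with
the sign chosen so that $\langle\nu',\nu_Y\rangle\ge0$. The reflection across
$(\nu'+\nu_Y)^\perp$ sends $\nu'$ to $-\nu_Y$. Composing it with $J$ gives an
isometry $O:T_XM\to T_YM$,
\[
O\xi=J\xi-\frac{\langle J\xi,\nu_Y\rangle}{1+\langle\nu',\nu_Y\rangle}
(\nu'+\nu_Y).
\]
Since $\langle J\xi,\nu_Y\rangle=dw_Y(J\xi)/W$, \eqref{first} shows that
\begin{equation}\label{Oxi}
|O\xi-\xi|\le Cr\big(\|\xi\|+|\langle p,\xi\rangle|\big).
\end{equation}
Define $S$ by $\langle S\xi,\xi\rangle=h_Y(O\xi,O\xi)$. Its eigenvalues are the
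principal curvatures at $Y$, so \eqref{a} holds.

Let $\eta(\xi)=O(\xi+\epsilon rS\xi)$, where $0<\epsilon\le1/C_0$, and put
\[
\tilde\phi(\exp_X\xi)=\Psi\big(\exp_Y\eta(\xi)-\exp_X\xi\big),
\]
using the exponential map of $M$. This function supports $\phi$ at $X$ and has
gradient $p$. Because $\epsilon r\|S\|\le1$,
\[
\begin{aligned}
h_Y(\eta,\eta)&\ge\langle S\xi,\xi\rangle+\epsilon r\|S\xi\|^2,\\
r^{-2}|\eta-\xi|^2&\le
C\big(\|\xi\|^2+\langle p,\xi\rangle^2+\epsilon^2\|S\xi\|^2\big).
\end{aligned}
\]
Inserting these in \eqref{second} and fixing $\epsilon$ small gives \eqref{b}.

\emph{Variation of the scale.} With $v$ fixed, the function
$t\mapsto(u(x+tv)-u(x))/t-b(t)$ attains its maximum, say $m_0$, at $t=r$. So
$u(x+tv)-u(x)-tb(t)-m_0t$ is nonpositive and vanishes at $t=r$. Therefore
\[
D^2u(y)(v,v)\le(rb)''(r).
\]
Let $\xi_0=O^{-1}(v,Du(y)\cdot v)$ and $\Pi=\pi O$. Then \eqref{c} follows from
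\eqref{h}, and \eqref{d} follows from \eqref{v} and \eqref{Oxi}.
\end{proof}

Regard the elements $a$ of $\cA$ as self-adjoint maps of $T_XM$, and set
\begin{equation}\label{E}
\cE=\frac1r\tr(aS)+\tr(aS^2)+\langle ap,p\rangle .
\end{equation}
All three terms are nonnegative. The next lemma shows that if $\cE$ is bounded,
then \eqref{c} controls $S$ in a direction where $a$ is small.

\begin{lemma}\label{split}
There are constants $c_1,C_1$ with the following property. Let $K\ge1$,
$0<\delta\le1$ and $P=\sqrt{K/\delta}$. Let $T_XM=E'\oplus E''$ be an
orthogonal splitting which is invariant under $a$, with $a\ge\delta$ on $E'$.
Suppose that
\[
\cE\le K,\qquad \dist(\mathbf e_i,\pi E')\ge\frac1{\sqrt n},\qquad
\rho P\le c_1 .
\]
Then there are a unit vector $\omega\in E''$ and a number $\beta\in[c_1,C_1]$
with
\[
(rb)''(r)\ge\beta\langle S\omega,\omega\rangle-C_1P .
\]
\end{lemma}

\begin{proof}
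The last two terms in \eqref{E} give
\begin{equation}\label{onE}
\|S\xi\|\le P\|\xi\|,\qquad|\langle p,\xi\rangle|\le P\|\xi\|
\qquad\text{for }\xi\in E'.
\end{equation}
Write $\xi_0=\xi'+\xi''$ according to the splitting. By \eqref{d}, the distance
from $\Pi\xi_0$ to $\pi E'$ is at least $L/\sqrt n-\Lambda\ge1$. By \eqref{a}
and \eqref{d} the map $\Pi$ is bounded by $C$. Using \eqref{d} and \eqref{onE}
we get
\[
1\le|\Pi\xi'-\pi\xi'|+|\Pi\xi''|\le C\rho P+C\|\xi''\|.
\]
Thus $c\le\|\xi''\|\le C$ if $c_1$ is small. Again by \eqref{onE},
\[
\langle S\xi_0,\xi_0\rangle
=\langle S\xi'',\xi''\rangle+\langle S\xi',\xi'+2\xi''\rangle
\ge\langle S\xi'',\xi''\rangle-CP .
\]
The claim follows from \eqref{c}, with $\omega=\xi''/\|\xi''\|$ and
$\beta=W\|\xi''\|^2$.
\end{proof}

To combine Lemmas \ref{alg} and \ref{split} we need a wide gap in the spectrum
of $a$. We obtain one by using $n$ profiles on widely separated scales.

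\begin{proof}[Proof of Theorem \ref{barrier}]
Let $K\ge1$ and $A=\max(2KC_0,\,3n\sqrt K)$. We choose numbers
$1=\delta_0>\delta_1>\dots>\delta_n>0$ and profiles $b_1,\dots,b_n$
inductively. Given $\delta_{\ell-1}$, put
\[
P_\ell=\sqrt{K/\delta_{\ell-1}},\qquad
\rho_\ell=\min\Big(\rho_0,\ \frac1{2K},\ \frac{c_1}{P_\ell}\Big).
\]
By \eqref{O} and Lemma \ref{profile} there is a profile $b_\ell$ on an
interval $[\rho'_\ell,\rho_\ell]$ such that
\begin{equation}\label{bl}
(rb_\ell)''\le c_1\tau_A(2Kr)-C_1(A+P_\ell)-1 .
\end{equation}
Then let $\delta_\ell<\delta_{\ell-1}$ be small enough for Lemma \ref{alg} with
$s_0=2K\rho'_\ell$. None of these choices depends on $M$.

Let $\phi_{i\ell}$ be the function \eqref{phi} with index $i$ and profile
$b_\ell$. Fix $X\in M'$, take $a=\cF^{-1}\operatorname{diag}(f_1,\dots,f_n)$ in
a principal frame at $X$, and let $\cE_{i\ell}$ be the corresponding
quantities \eqref{E}. We claim that
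\begin{equation}\label{claim}
\min_jf_j\le\delta_n\cF\quad\Longrightarrow\quad
\max_{i,\ell}\cE_{i\ell}>K .
\end{equation}

Suppose the smallest eigenvalue of $a$ is at most $\delta_n$. There are only
$n-1$ other eigenvalues, so one of the $n$ intervals
$(\delta_\ell,\delta_{\ell-1})$ contains none. This gives a spectral splitting
$T_XM=E'\oplus E''$ with $a\ge\delta_{\ell-1}$ on $E'$, $a\le\delta_\ell$ on
$E''$, and $E''\ne0$. The proper subspace $\pi E'$ of $\R^n$ has a unit normal,
one of whose components is at least $1/\sqrt n$ in absolute value. Hence
$\dist(\mathbf e_i,\pi E')\ge1/\sqrt n$ for some $i$.

Assume that $\cE_{i\ell}\le K$ for this $i$ and $\ell$, and let $\omega$ and
$\beta$ be given by Lemma \ref{split}. With $s=2Kr\in[2K\rho'_\ell,1]$ we have
\[
S\le\frac AsI,\qquad \tr(aS)\le\frac s2,\qquad
\tr(aS^2)\le\Big(\frac A{3n}\Big)^2,\qquad
\langle a\omega,\omega\rangle\le\delta_\ell .
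\]
By Lemma \ref{alg}, $\tau_A(2Kr)$ is finite and
$\langle S\omega,\omega\rangle\ge\tau_A(2Kr)-A$. Therefore
\[
(rb_\ell)''(r)\ge c_1\tau_A(2Kr)-C_1A-C_1P_\ell .
\]
This contradicts \eqref{bl} and proves \eqref{claim}. Since every
$\cE_{i\ell}$ is nonnegative, it follows that in all cases
\begin{equation}\label{sumE}
\sum_{i,\ell}\cE_{i\ell}\ge K\Big(1-\frac{\min_jf_j}{\delta_n\cF}\Big).
\end{equation}

Let $B=C+1$, with $C$ from \eqref{b}, and define
\[
\Phi=\frac{e^{-B\Lambda(L+2\Lambda)}}{n^2}\sum_{i,\ell=1}^ne^{B\phi_{i\ell}} .
\]
Then $0\le\Phi\le1$ by \eqref{phibound}. The same expression in the functions
$\tilde\phi_{i\ell}$ gives a function $\tilde\Phi$ which supports $\Phi$ at
$X$. Put $\rho_*=\min_\ell\rho'_\ell$. By \eqref{a},
$|\nabla\tilde\Phi|\le C/\rho_*$. We contract \eqref{b} with $a$ and use
$\nabla^2e^{B\tilde\phi}=Be^{B\tilde\phi}(\nabla^2\tilde\phi+B\,p\otimes p)$,
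together with \eqref{phibound} and $\tr(ah)=f(\kappa)/\cF$. The result is
\[
\tr(a\nabla^2\tilde\Phi)\ge c\sum_{i,\ell}\cE_{i\ell}-C
-\frac C{\rho_*}\,\frac{f(\kappa)}{\cF}.
\]
Multiplying by $\cF$ and using \eqref{sumE}, we obtain \eqref{key} with $cK-C$
in place of $K$. Since $c$ and $C$ do not depend on $K$, the theorem follows.
\end{proof}

\section{Interior curvature estimates}\label{sest}

We now prove Theorem \ref{main}. The computation follows the Pogorelov type
argument of \cite{CNS5,SUW}, with a cutoff function supplied by
Theorem~\ref{barrier}. After multiplying $g$ by a constant we may assume
$\psi\ge1$. Constants $C$ depend only on the data in Theorem \ref{main}, while
constants $C_K$ may also depend on a number $K$ to be fixed later.

In a principal frame $e_1,\dots,e_n$ with $\kappa_1\ge\dots\ge\kappa_n$, let
$\psi_k$ be the derivative of $\psi(X,\cdot)$ at $\nu$ in the direction $e_k$.
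Put
\[
\cL=\sum f_i\nabla_{ii}-\sum\psi_k\nabla_k,\qquad Q=\sum f_i\kappa_i^2 .
\]
By \eqref{euler}, constants can be absorbed into multiples of $\cF$.
Differentiating \eqref{eq} gives, wherever $\kappa_1\ge1$,
\begin{gather}
\sum_if_ih_{iik}=\kappa_k\psi_k+O(1),\label{d1}\\
\sum_if_ih_{ii11}+F^{ij,kl}h_{ij1}h_{kl1}\ge
\kappa_1^2\nabla^2_\nu\psi(e_1,e_1)+\sum\psi_kh_{11k}-C\kappa_1 .\label{d2}
\end{gather}

Let $E=-\partial/\partial x_{n+1}$ and $\alpha=\langle E,\nu\rangle=1/W$. Then
$2\alpha_0\le\alpha\le C$ for some constant $\alpha_0>0$, and
\[
\begin{aligned}
\nabla_i\alpha&=\kappa_i\langle E,e_i\rangle+O(1),\\
\nabla_{ii}\alpha&=\sum_kh_{iik}\langle E,e_k\rangle-\kappa_i^2\alpha
+O(1+|\kappa_i|).
\end{aligned}
\]
By \eqref{d1}, $\cL\alpha\le-\alpha Q+C\cF+C\sum f_i|\kappa_i|$. Let
$\chi=-\log(\alpha-\alpha_0)$ and $\chi_i=\nabla_i\chi$. Since
$\alpha/(\alpha-\alpha_0)\ge1+3c_0$ for a constant $c_0>0$, the
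Cauchy--Schwarz inequality gives
\begin{equation}\label{chi}
\cL\chi\ge(1+2c_0)Q+\sum f_i\chi_i^2-C\cF,\qquad
|\chi_i|\le C(1+|\kappa_i|).
\end{equation}

Fix $x_0\in B_1$, let $\Phi$ be given by Theorem \ref{barrier}, and put
\[
\varphi=\Phi+1-8|x-x_0|^2 .
\]
Then $\varphi\le2$, $\varphi\ge1$ at $x_0$, and $\varphi\le0$ where
$|x-x_0|=\frac12$. So the function $\varphi_+^4\kappa_1e^\chi$ attains its
maximum over $\overline B_{1/2}(x_0)$ at an interior point $X$ with
$\varphi(X)>0$. It suffices to bound $\varphi\kappa_1$ at $X$, and we may
assume $\kappa_1\ge1$ there.

Replace $\Phi$ by its supporting function at $X$, keeping the notation
$\varphi$ and writing $\varphi_i=\nabla_i\varphi$. Since
$\sum f_i\kappa_i=\psi$, we have $\cL|x-x_0|^2\le C\cF$. By \eqref{key}, at $X$,
\begin{equation}\label{cut}
|\nabla\varphi|\le C_K,\qquad \cL\varphi\ge(K-C)\cF-C_K(1+f_1).
\end{equation}
Extend $e_1$ by parallel transport along the geodesics from $X$. Then
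$\log h_{11}+\chi+4\log\varphi$ has a local maximum at $X$. With
$z_i=h_{11i}/\kappa_1$ this gives
\begin{gather}
z_i+\chi_i+4\varphi_i/\varphi=0,\label{crit}\\
0\ge\frac{\cL h_{11}}{\kappa_1}-\sum f_iz_i^2+\cL\chi
+4\frac{\cL\varphi}\varphi-4\sum f_i\frac{\varphi_i^2}{\varphi^2}.\label{max}
\end{gather}

By \eqref{simons}, \eqref{euler} and \eqref{d2},
\begin{equation}\label{Lh}
\frac{\cL h_{11}}{\kappa_1}\ge\kappa_1\big(\psi+\nabla_\nu^2\psi(e_1,e_1)\big)
-Q-C\cF-\frac1{\kappa_1}F^{ij,kl}h_{ij1}h_{kl1}.
\end{equation}
Under \eqref{psi} the first term on the right is at least $\theta\kappa_1$.
If instead $f\sum f_i\ge c|\kappa|$, then $\kappa_1\le C\cF$ and this term is
at least $\kappa_1-C\cF$; in that case we put $\theta=1$.

Let
\[
I=\{i:\ \kappa_i>-\kappa_1/8,\ f_i>8f_1\}.
\]
For $i\in I$ we have $\kappa_i<\kappa_1$, so \eqref{AG} and \eqref{simons}
give
\[
-\frac1{\kappa_1}F^{ij,kl}h_{ij1}h_{kl1}
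\ge\frac{14}9\sum_{i\in I}f_i\frac{h_{1i1}^2}{\kappa_1^2}
\ge\frac32\sum_{i\in I}f_iz_i^2-C\cF .
\]
Combining this with \eqref{chi}, \eqref{max} and \eqref{Lh}, we find
\begin{equation}\label{comb}
\begin{aligned}
0\ge{}&\theta\kappa_1+2c_0Q-C\cF+4\frac{\cL\varphi}\varphi
+\sum_{i\in I}f_i\Big(\frac12z_i^2+\chi_i^2
-4\frac{\varphi_i^2}{\varphi^2}\Big)\\
&+\sum_{i\notin I}f_i\Big(\chi_i^2-z_i^2-4\frac{\varphi_i^2}{\varphi^2}\Big).
\end{aligned}
\end{equation}

By \eqref{crit}, $4\varphi_i^2/\varphi^2\le\frac12(z_i^2+\chi_i^2)$, so the sum
over $I$ is nonnegative. For $i\notin I$ we have $f_i\kappa_1^2\le64Q$, and
\eqref{crit} gives
\[
z_i^2\le(1+\epsilon)\chi_i^2
+16\Big(1+\frac1\epsilon\Big)\frac{\varphi_i^2}{\varphi^2}.
\]
By \eqref{chi} we can fix $\epsilon>0$ so that
$\epsilon\sum f_i\chi_i^2\le c_0Q+C\cF$. The second sum in \eqref{comb} is then
at least $-c_0Q-C\cF-C_KQ/(\varphi\kappa_1)^2$.

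Now use \eqref{cut}, and fix $K$ so large that $4(K-C)\cF/\varphi$ dominates
all the terms $C\cF$. This is possible because $\varphi\le2$ and the constants
$C$ do not depend on $K$. Since $f_1/\varphi\le2Q/(\varphi\kappa_1)^2$, we
arrive at
\[
0\ge\Big(\theta\kappa_1-\frac{C_K}\varphi\Big)
+\Big(c_0-\frac{C_K}{(\varphi\kappa_1)^2}\Big)Q .
\]
Hence $\varphi\kappa_1$ is bounded at $X$. This bounds $\kappa_1$ over $x_0$,
and therefore $|\kappa|$ by admissibility. Theorem \ref{main} is proved.\qed

\section{Failure of the estimate}\label{sfail}

In this section we prove Theorem \ref{converse}. As in the examples of
Pogorelov and Urbas, the curvature will blow up along an $m$-dimensional
submanifold. A warped ambient metric lets us reduce the construction to an
ordinary differential equation.

Let $d=n-m$. For small $\rho>0$ let $k(\rho)$ be the mean value of
$\tau_{A,\mu}$ over $[4A\rho,8A\rho]$. Then $k$ is continuous and nonnegative,
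and it is integrable near $0$ by Fubini's theorem. Some $s\in[4A\rho,8A\rho]$
has $\tau_{A,\mu}(s)\le k(\rho)$, so the monotonicity of $f$ gives
\begin{equation}\label{sub}
f(\bar\kappa)\ge1,\qquad
\bar\kappa:=\Big(\mu+8A\rho\one_m,\ \frac1{4\rho}\one_{d-1},\ k(\rho)\Big).
\end{equation}
By hypothesis $f(\mu,t\one_d)=0$ for all $t$. We fix $R>0$ so small that
\eqref{sub} holds on $(0,R]$ and
\begin{equation}\label{R}
\int_0^Rk\,d\rho\le\frac14,\qquad f(\mu+2R\one_m,0)<\frac12 .
\end{equation}

Put $K=32A$. On $\R^m\times\R^d\times\R$, with coordinates $(x,y,z)$, consider
the metric
\[
g=\sum_{j=1}^me^{2\varphi_j}dx_j^2+|dy|^2+dz^2,\qquad
\varphi_j=\frac K2|y|^2-\frac12z^2-\mu_jz .
\]
For a graph $z=U(\rho)$, $\rho=|y|$, write $q=U'/\sqrt{1+U'^2}$ and
$c=\sqrt{1-q^2}$. Its downward normal is $\nu=(0,qy/\rho,-c)$. Each
$\partial/\partial x_j$ is a principal direction with curvature
$\partial_\nu\varphi_j$, and the other curvatures are the Euclidean ones. Thus
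\begin{equation}\label{kappa}
\kappa=\Big(c(\mu+U\one_m)+K\rho q\one_m,\ \frac q\rho\one_{d-1},\ q'\Big).
\end{equation}
For $0<\epsilon\le R$ we shall solve $f(\kappa)=\frac12$ on $[0,R]$ with
$U(0)=\epsilon$ and $q(0)=0$.

\emph{Local existence.} By \eqref{sub},
$f(\mu+\epsilon\one_m,t\one_d)\ge1$ for large $t$. So there is $t_\epsilon$
with $f(\mu+\epsilon\one_m,t_\epsilon\one_d)=\frac12$, and $t_\epsilon>0$ by
\eqref{R}. Since $f$ is continuous and $f(\mu,t\one_d)\equiv0$,
\begin{equation}\label{blow}
t_\epsilon\to\infty\qquad\text{as }\epsilon\to0 .
\end{equation}
Put $q=\rho v$. Near $(\rho,U,v)=(0,\epsilon,t_\epsilon)$ the implicit function
theorem turns the equation into $q'=G(\rho,U,v)$ with $G$ smooth. At this
point $G=t_\epsilon$, and $G_v=1-d$ by the symmetry of $f$. Hence
$H=G-t_\epsilon+(d-1)(v-t_\epsilon)$ and $H_v$ both vanish there. The problem
becomes
\[
v(\rho)=t_\epsilon+\rho^{-d}\int_0^\rho t^{d-1}H(t,U,v)\,dt,\qquad
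U(\rho)=\epsilon+\int_0^\rho\frac{tv\,dt}{\sqrt{1-t^2v^2}} .
\]
On a short interval this is a contraction on a small ball about $t_\epsilon$ in
the space of continuous functions $v$. For the fixed point, $q'$ and $q/\rho$
both tend to $t_\epsilon$ at $0$. So $U(|y|)$ is $C^2$, and it is smooth by
elliptic regularity.

\emph{The gradient bound.} We claim that, as long as the solution exists and
$0<\rho\le R$,
\begin{equation}\label{qb}
0<q<\bar q:=\frac14+\int_0^\rho k\le\frac12 .
\end{equation}
This holds near $0$, and while it holds we have $\epsilon\le U\le2R$. At a
first point where $q=0$ we would have $q'\le0$, so
$\frac12\le f(\mu+2R\one_m,0)$, contrary to \eqref{R}. At a first point where
$q=\bar q$ we would have $q\ge\frac14$ and $q'\ge k$. Then
$\kappa\ge c\bar\kappa$ componentwise, so $f(\kappa)\ge c\ge\sqrt3/2$, which is
again impossible. This proves \eqref{qb}.

\emph{Continuation.} Order the components as in \eqref{kappa}, and set
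\[
\cF_1=\sum_{j\le m}f_j,\qquad \cF_2=\sum_{m<j<n}f_j,\qquad
E=\sum_{j\le m}f_j(\mu_j+U).
\]
Consider a point where $q'\ge\max(k,1/\rho)$. Euler's identity gives
$cE+f_nq'\le\frac12$, and so $E+f_nk\le1/\sqrt3$. By \eqref{euler} and
\eqref{sub},
\[
1\le\sum f_j\bar\kappa_j\le E+f_nk+8A\rho\cF_1+\frac{\cF_2}{4\rho}.
\]
It follows that
\[
K\rho\cF_1+\frac{\cF_2}{2\rho}\ge2\Big(1-\frac1{\sqrt3}\Big)>\frac13
\ge\frac qcE .
\]
On the other hand, differentiating the equation and using $cU'=q$ and
$q/\rho\le q'/2$, we get
\[
\begin{aligned}
f_nq''&=\frac{qq'}cE-\big((1+K)q+K\rho q'\big)\cF_1
-\frac1\rho\Big(q'-\frac q\rho\Big)\cF_2\\
&\le q'\Big(\frac qcE-K\rho\cF_1-\frac{\cF_2}{2\rho}\Big)<0 .
\end{aligned}
\]
So $q'$ stays bounded above as $\rho$ approaches any $\rho_*\in(0,R]$. By
admissibility $\kappa$ then stays in a compact subset of
$\{f=\frac12\}\subset\Gamma$. Near such a set the equation is a regular first
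order system for $(U,q)$, so the solution continues past $\rho_*$.

We have obtained smooth solutions on $\{|y|\le R\}$ with $|U|\le2R$ and
$|U'|\le1$, and one of their principal curvatures at $y=0$ is $t_\epsilon$.
Dilating the coordinates by $2/R$ puts them in the form \eqref{graph} with
$\Lambda=5$, and replacing $g$ by $g/4$ makes the equation $f(\kappa)=1$. In
view of \eqref{blow}, Theorem \ref{converse} is proved.\qed

\section{The classification}\label{sclass}

It remains to prove Theorem \ref{class}. Call $(\mu,t)$ a \emph{competitor} if
it satisfies the conditions in \eqref{tau}.

\emph{Part} (i). If $\Gamma_\infty=\R^{n-1}$ there are no competitors and
$\tau_A=\infty$. In general a competitor lies within $\sqrt n\,s$ of
$\partial\Gamma$, because $(\mu-s\one,t)\notin\Gamma$. If $t\le A/s$, the
assumed bound on $f$ gives $1\le C_As^{2\gamma-1}$, which is false for small
$s$. So $\tau_A(s)\ge A/s$ for small $s$, and Theorem \ref{main} applies.

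\emph{Part} (ii). Let $(\mu,t)$ be a competitor. The $m$ smallest components
of $\mu$ have mean at most $s$. By concavity and symmetry, replacing them by
their mean does not decrease $f$. Hence
\[
f\Big(s\one_m,\ \frac As\one_{n-m-1},\ t\Big)\ge1 .
\]
Conversely, a vector of this form with $t\ge0$ and $f\ge1$ is a competitor.
Thus $\tau_A=\tau_{A,0}$, where $0\in\R^m$. Also $(0,t\one_{n-m})\notin\Gamma$
for all $t$, since $(0,t\one_{n-m-1})\notin\cP_m$. So either \eqref{O} holds
and Theorem \ref{main} applies, or it fails and Theorem \ref{converse}
applies.

When $m=n-1$, the function $\tau_{A,0}$ is nonincreasing and independent of
$A$. It is integrable near $0$ if and only if the region
$\{(s,t):0<s<t,\ f(s\one,t)<1\}$, on which $s<1/f(\one)$, has finite area. The
substitution $s=\epsilon t$ shows that this area is half the integral in
\eqref{simple}.

\emph{Part} (iii). Let $q_j=\sigma_j/\sigma_{j-1}$. We recall that on
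$\Gamma_j$ this function is concave and strictly increasing in each variable,
satisfies $q_j\le C\sigma_1$ and $\sum_i\partial_iq_j\le n$, and tends to zero
at the boundary. In particular $f$ is a curvature function. Here
$\Gamma_\infty$ is the cone $\Gamma_{k-1}$ of $\R^{n-1}$. Put
$\alpha'=1-\alpha_k-\alpha_{k-1}$.

Let $(\mu,t)$ be a competitor with $t\le A/s$. Since $\mu\in\Gamma_{k-1}$ and
$\mu-s\one\notin\Gamma_{k-1}$, we have $q_{k-1}(\mu)\le ns$. Using
$\sigma_j(\mu,t)=\sigma_j(\mu)+t\sigma_{j-1}(\mu)$, with $\sigma_{-1}=0$, we
obtain
\[
q_k(\mu,t)\le\lim_{t'\to\infty}q_k(\mu,t')=q_{k-1}(\mu)\le ns,\qquad
q_{k-1}(\mu,t)\le t+ns .
\]
The remaining quotients are at most $CA/s$. Therefore
\[
1\le f(\mu,t)\le C_A\,s^{2\alpha_k-1}\big(st+ns^2\big)^{\alpha_{k-1}} .
\]
If $\alpha_k>\frac12$ this is impossible for small $s$. If $\alpha_k=\frac12$
and $\alpha_{k-1}>0$ it forces $t\ge c_A/s$ for small $s$, with $c_A>0$. In
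both cases $s\tau_A(s)$ has a positive lower bound near $0$. So \eqref{O}
holds and $f$ has interior estimates.

In the remaining cases take $m=n-k+1$ and $\mu=0\in\R^m$. Then
$(0,t\one_{k-1})\notin\Gamma_k$ for all $t$. For a vector with positive
components, $q_j$ is comparable to the $j$th largest component. So for
$s\le t\le A/s$,
\[
f\Big(s\one_m,\ \frac As\one_{k-2},\ t\Big)
\ge cA^{\alpha'}s^{2\alpha_k-1}(st)^{\alpha_{k-1}},
\]
where $c>0$ does not depend on $A$. If $\alpha_k<\frac12$, choose
$\beta\in(0,1)$ with $\beta\alpha_{k-1}<1-2\alpha_k$; then
$\tau_{1,0}(s)\le s^{\beta-1}$ for small $s$. If $\alpha_k=\frac12$ and
$\alpha_{k-1}=0$, then $\alpha'=\frac12$ and $\tau_{A,0}\le1$ for large $A$.
In both cases Theorem \ref{converse} shows that $f$ does not have interior
estimates, and hence \eqref{O} fails by Theorem \ref{main}.\qed

\begin{thebibliography}{99}

\bibitem{Andrews}
B. Andrews, \emph{Contraction of convex hypersurfaces in Euclidean space},
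Calc. Var. PDE \textbf{2} (1994), 151--171.

\bibitem{ALM}
B. Andrews, M. Langford and J. McCoy, \emph{Non-collapsing in fully non-linear
curvature flows}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{30}
(2013), 23--32.

\bibitem{CNS3}
L. Caffarelli, L. Nirenberg and J. Spruck, \emph{The Dirichlet problem for
nonlinear second order elliptic equations III: Functions of the eigenvalues of
the Hessian}, Acta Math. \textbf{155} (1985), 261--301.

\bibitem{CNS5}
L. Caffarelli, L. Nirenberg and J. Spruck, \emph{Nonlinear second-order
elliptic equations V: The Dirichlet problem for Weingarten hypersurfaces},
Comm. Pure Appl. Math. \textbf{41} (1988), 47--70.

\bibitem{Catlin}
D. Catlin, \emph{Global regularity of the $\bar\partial$-Neumann problem},
Proc. Sympos. Pure Math. \textbf{41} (1984), 39--49.

\bibitem{Gerhardt}
C. Gerhardt, \emph{Closed Weingarten hypersurfaces in Riemannian manifolds},
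J. Differential Geom. \textbf{43} (1996), 612--641.

\bibitem{GJ}
B. Guan and H. Jiao, \emph{Second order estimates for Hessian type fully
nonlinear elliptic equations on Riemannian manifolds}, Calc. Var. PDE
\textbf{54} (2015), 2693--2712.

\bibitem{GQ}
P. Guan and G. Qiu, \emph{Interior $C^2$ regularity of convex solutions to
prescribing scalar curvature equations}, Duke Math. J. \textbf{168} (2019),
1641--1663.

\bibitem{GRW}
P. Guan, C. Ren and Z. Wang, \emph{Global $C^2$ estimates for convex solutions
of curvature equations}, Comm. Pure Appl. Math. \textbf{68} (2015),
1287--1325.

\bibitem{HM}
F. Han and Y. Ma, \emph{Interior curvature estimates for graphical curvature
quotient equations}, arXiv:2609.39276.

\bibitem{Heinz}
E. Heinz, \emph{On elliptic Monge--Amp\`ere equations and Weyl's embedding
problem}, J. Analyse Math. \textbf{7} (1959), 1--52.

\bibitem{HLT}
J.-Y. Hung, J. Liu and N. Trudinger, \emph{A new approach to interior
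estimates for fully nonlinear elliptic equations}, arXiv:2610.15457.

\bibitem{IL}
H. Ishii and P.-L. Lions, \emph{Viscosity solutions of fully nonlinear
second-order elliptic partial differential equations}, J. Differential
Equations \textbf{83} (1990), 26--78.

\bibitem{LW}
Z. Li and K. Wu, \emph{Interior Hessian estimates for the quadratic Hessian
equation}, arXiv:2608.23233.

\bibitem{LW2}
Z. Li and K. Wu, \emph{Interior Hessian estimates for $k$-convex solutions of
Hessian quotient equations}, arXiv:2610.18252.

\bibitem{Liu}
J. Liu, \emph{Interior curvature estimate for curvature quotient equations on
convex hypersurfaces}, arXiv:2505.00360.

\bibitem{Pog}
A. V. Pogorelov, \emph{The Minkowski Multidimensional Problem}, Winston,
Washington, 1978.

\bibitem{Qiu}
G. Qiu, \emph{Interior curvature estimates for hypersurfaces of prescribing
scalar curvature in dimension three}, Amer. J. Math. \textbf{146} (2024),
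579--605.

\bibitem{QY}
G. Qiu and J. Yan, \emph{Interior curvature estimates for the graphical scalar
curvature equation in all dimensions}, arXiv:2609.02581.

\bibitem{QY2}
G. Qiu and J. Yan, \emph{Interior estimates for Hessian quotient equations},
arXiv:2609.24549.

\bibitem{SY}
R. Shankar and Y. Yuan, \emph{Hessian estimates for the sigma-2 equation in
dimension four}, Ann. of Math. (2) \textbf{201} (2025), 489--513.

\bibitem{SUW}
W. Sheng, J. Urbas and X.-J. Wang, \emph{Interior curvature bounds for a class
of curvature equations}, Duke Math. J. \textbf{123} (2004), 235--264.

\bibitem{Urbas}
J. Urbas, \emph{On the existence of nonclassical solutions for two classes of
fully nonlinear elliptic equations}, Indiana Univ. Math. J. \textbf{39}
(1990), 355--382.

\bibitem{Wang}
B. Wang, \emph{Interior curvature estimates for convex solutions of a
prescribed curvature quotient equation}, arXiv:2608.20188.

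\bibitem{WY}
M. Warren and Y. Yuan, \emph{Hessian estimates for the sigma-2 equation in
dimension 3}, Comm. Pure Appl. Math. \textbf{62} (2009), 305--321.

\end{thebibliography}

\end{document}
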